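# Positive braids with a full twist are determined by their closures, and the classification of Lorenz links

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if a link is the closure of a positive $n$-braid containing a full twist, then every $n$-braid with the same closure is conjugate to that braid. This proves the conjecture of Birman and Kofman on minimal braid representatives of Lorenz links, and it classifies Lorenz links by conjugacy classes of explicit braids. We also show that any two minimal-crossing diagrams of such a link differ by Reidemeister III moves. The proof uses pseudoholomorphic spheres.

## 1. Introduction

All links are oriented. Let $\Delta^2\in B_n$ be the full twist, where $n\ge2$. A braid is *twist positive* if it equals $\Delta^2\gamma$ with $\gamma$ a positive braid, possibly trivial.

Lorenz links are the finite collections of closed orbits on the Lorenz template. As usual, we discard the two boundary orbits. They coincide with modular links [Gh] and with T-links [BK]. Birman and Williams showed that a Lorenz link of trip number $t\ge 2$ is the closure of the twist positive braid

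$$
M=\Delta^2\prod_{i=1}^{t-1}(\sigma_1\cdots\sigma_i)^{n_i}\prod_{i=1}^{t-1}(\sigma_{t-1}\cdots\sigma_{t-i})^{m_i}\in B_t ,\tag{1}
$$

where the exponents $n_i,m_i\ge0$ are read from the symbolic dynamics ([BW], [BK, §4]). Trip number one gives the unknot.

Different orbits can give the same link, and the classification problem asks when this happens. Birman and Kofman conjectured that any two $t$-braid representatives of a Lorenz link are conjugate [BK, Conjecture 1].

### Previous results

- Franks and Williams [FW] proved that the closure of a twist positive $n$-braid has braid index $n$.
- The conjecture holds for torus links, by work of Schubert, and for $t\le3$, by the classification of closed 3-braids [BM2]. See [BK, §4].
- Birman and Menasco [BM1] proved that any link has finitely many minimal braid representatives up to conjugacy and exchange moves.
- Malyutin and Netsvetaev [MN] (see also [It1]) obtained uniqueness for sufficiently twisted $n$-braids. The required number of full twists depends on $n$ and is not explicit, whereas (1) guarantees only one.
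- Etnyre and Van Horn-Morris [EV, Theorem 1.14] proved that every minimal braid representative of a twist positive closure is quasipositive.

More recent work treats the satellite structure and geometric type of these links [It2, dP]. To my knowledge the conjecture has remained open, even when both representatives have the form (1).

### New results

**Theorem A.** *Let $\beta\in B_n$ be twist positive. Every $\beta'\in B_n$ whose closure is isotopic to the closure of $\beta$ is conjugate to $\beta$.*

No positivity is assumed of $\beta'$. Together with (1) and [FW], this gives the following.

**Corollary B (classification of Lorenz links).** *The Birman–Kofman conjecture is true. Two Lorenz links are isotopic if and only if they have the same trip number $t$ and their braids (1) are conjugate in $B_t$.*

Garside's conjugacy algorithm [Ga, EM] therefore decides isotopy of Lorenz links. Every conjugacy invariant of $M$, such as its entropy or its Burau spectrum, is an invariant of the link.

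We also obtain an analogue of the Tait flyping theorem.

**Theorem C.** *Let $L$ be the closure of a twist positive $\beta\in B_n$. Consider diagrams of $L$ on $S^2$.*

1. *Every diagram with $n$ Seifert circles is a closed braid diagram of a conjugate of $\beta$.*
2. *The minimal-crossing diagrams are exactly the closures of the positive words conjugate to $\beta$. Any two are related by Reidemeister III moves and isotopies of $S^2$.*

Theorem A follows from a statement about transverse links in the standard contact $S^3$.

**Theorem D.** *Let $\beta\in B_n$ be twist positive, and let $\beta'\in B_{n'}$ with $n'\le n$. If their closures are transversely isotopic, then $n'=n$ and $\beta'$ is conjugate to $\beta$.*

A half twist does not suffice in Theorem A. The 3-braids $\sigma_1^2\sigma_2^3\sigma_1^4\Delta$ and $\sigma_1^4\sigma_2^3\sigma_1^2\Delta$ are conjugate to $\sigma_1^3\sigma_2^3\sigma_1^5\sigma_2$ and $\sigma_1^5\sigma_2^3\sigma_1^3\sigma_2$, whose closures differ by a flype. They are not conjugate to each other, because their images in $\mathrm{PSL}_2(\mathbb Z)$ have the distinct cyclic words $\mathsf{LLRLRR}$ and $\mathsf{LLRRLR}$.

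### Idea of the proof

A complex curve through a plane curve singularity of multiplicity $n$ meets it at least $n$ times. Equality holds only if the curve is smooth and transverse to the tangent cone. For every twist positive $\beta$ we construct a pseudoholomorphic singularity with link $\hat\beta$ and this same property. The almost complex structure is only continuous at the singular point.

A transverse isotopy extends the singularity to a symplectic surface in $S^2\times S^2$ whose outer boundary is the braid $\beta'$. The multiplicity property forces the ruling by holomorphic spheres to have exactly one leaf through the singular point. Comparing the monodromy near that leaf with the monodromy at the boundary gives the conjugacy.

The use of pseudoholomorphic pencils to braid symplectic surfaces goes back to Gromov [Gr] and Boileau–Orevkov [BO]. The polynomial loops of Lemma 1 come from Rudolph [Ru] and Bode–Dennis [BD].

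## 2. Conventions and quoted results

A *geometric braid* is a smooth loop $b(t)=\{b_1(t),\dots,b_n(t)\}$ of $n$-point subsets of $\mathbb C$, with $t\in\mathbb R/2\pi\mathbb Z$. Free homotopy classes of such loops are conjugacy classes in $B_n$. The generator $\sigma_i$ is a counterclockwise half turn, so multiplying $b$ by $e^{it}$ multiplies the braid by $\Delta^2$. (The mirror convention of [BK] does not affect Theorem A or its consequences.) We write $e(\beta)$ for the exponent sum.

On $\mathbb C^2$ put $\alpha=\frac12\operatorname{Im}(\bar z\,dz+\bar w\,dw)$, and let

$$\operatorname{Cone}(b)=\{(re^{it},\,rb_j(t)):r>0\}.$$

Call $b$ *admissible* if $1+\operatorname{Im}(\bar b_j\dot b_j)>0$ everywhere. This can be arranged by scaling $b$ down. Then $\operatorname{Cone}(b)\cap S^3$ is positively transverse to $\ker\alpha$. This link is the transverse closure of the braid. Its transverse isotopy class depends only on the conjugacy class, and its self-linking number is $e(\beta)-n$.

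Let $X=S^2\times S^2$, where $S^2=\mathbb C\cup\{\infty\}$. Give both factors the same area form, Euclidean on the disc of radius $4$, and let $\omega$ be the sum. Put $A=[\mathrm{pt}\times S^2]$.

We use the following results.

**(T1)** [Mo, FW]. The $v$-degrees of the HOMFLY polynomial of the closure of $\beta\in B_n$ lie in $[e(\beta)-n+1,\ e(\beta)+n-1]$. If $\beta$ is twist positive, both endpoints are attained.

**(T2)** [EV, Theorem 1.6 and Corollary 1.10]. Let $L$ be the non-split closure of a positive braid $\beta\in B_n$. The maximal Euler characteristic of a Seifert surface is $\chi(L)=n-e(\beta)$. Any two transverse representatives of $L$ with self-linking number $-\chi(L)$ are transversely isotopic.

**(T3)** [Gr, 2.4.A], [MS, §9.4]. For every smooth $\omega$-tame almost complex structure $J$ on $X$, the $J$-holomorphic spheres in class $A$ are embedded and are the fibres of a smooth bundle $X\to S^2$. We call them *$J$-leaves*.

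**(T4)** Suppose smooth tame structures $J_i$ converge uniformly to a continuous tame structure $J$. Then every sequence of $J_i$-leaves has a subsequence which, suitably parametrized, converges uniformly to a $J$-holomorphic map $S^2\to X$ in class $A$.

Here a $J$-holomorphic map is continuous, lies in $W^{1,2}$, and satisfies the Cauchy–Riemann equation almost everywhere. It is smooth wherever $J$ is. Statement (T4) is a case of Gromov compactness for continuous structures [IS, Theorem 1.1]. The stable limit has only one component because $\omega(A)$ is the least positive value of $\omega$ on $H_2(X;\mathbb Z)$.

**(T5)** (Artin; [Bi, §1.4]). The group $B_n$ acts faithfully on $F_n=\langle g_1,\dots,g_n\rangle$. An endomorphism of $F_n$ belongs to $B_n$ if and only if it fixes $g_1\cdots g_n$ and permutes the conjugacy classes of the $g_i$. The full twist acts as conjugation by $(g_1\cdots g_n)^{\pm1}$.

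For smooth $J$ we also use unique continuation, the similarity principle and positivity of intersections [MS, Chapter 2 and Appendix E]. In particular, an isolated intersection of two $J$-curves has positive multiplicity, and this multiplicity is one only if the intersection is transverse.

**Theorem D implies Theorem A.** By (T1), the interval associated with $\beta'$ contains the interval associated with $\beta$. They have the same length, so $e(\beta')=e(\beta)$. Both transverse closures therefore have self-linking number $-\chi(L)$. They are transversely isotopic by (T2), and Theorem D applies. ∎

## 3. A singularity of multiplicity $n$

### 3.1 Loops of polynomials

**Lemma 1.** *Let $\gamma\in B_d$ be given by a positive word in which every generator occurs, with $d=1$ allowed. Then $\Delta^2\gamma$ is represented by the roots of a smooth loop $p_t$ of monic polynomials of degree $d$ with simple roots, such that*

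$$\operatorname{Im}(\partial_tp_t/p_t)>d\quad\text{at every critical point of }p_t .$$

*Proof.* For $d=1$ take $p_t(f)=f$. Let $d\ge2$, and consider monic polynomials of degree $d$ with root sum zero and $d-1$ distinct critical values. Taking critical values is a covering map from this space onto the configuration space of $d-1$ points in $\mathbb C$ [Lo].

Choose such a polynomial $q$ close to one with simple real roots, so that its critical values $v_1,\dots,v_{d-1}$ have distinct arguments. Number them in the order of the critical points. The component of $q^{-1}([0,v_j])$ through the $j$th critical point is an almost straight arc joining the $j$th and $(j+1)$st roots.

Keeping the other critical values fixed, move $v_j$ radially almost to $0$, once counterclockwise around $0$, and radially back. This loop is contractible in the configuration space, so it lifts to a loop of polynomials. The two roots approach each other along the arc, are exchanged as in the local model $f^2+v$, and return. Thus the roots trace $\sigma_j$.

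Concatenate these loops smoothly according to the word $\gamma$. Each $\theta_j(t)=\arg v_j(t)$ is nondecreasing, with total increase $2\pi k_j>0$. For small $\eta>0$, replace $\theta_j$ by

$$(1-\eta)\theta_j(t)+\eta(\theta_j(0)+k_jt).$$

This is a small homotopy through loops of distinct nonzero critical values. It lifts, and produces a loop $q_t$ representing $\gamma$ with $\dot\theta_j>0$ everywhere.

Put $p_t(f)=e^{idt}q_t(e^{-it}f)$. Its roots represent $\Delta^2\gamma$, and its critical values are $e^{idt}v_j(t)$. The derivative of a critical value equals $\partial_tp_t$ at the corresponding critical point, which gives the inequality. ∎

Fix an irrational number $\kappa\in(1,2)$.

**Lemma 2.** *For $p_t$ as in Lemma 1, there are smooth functions $V,G:S^1\times\mathbb C\to\mathbb C$ and constants $R>0$ and $c>d$ such that*

$$\partial_tp_t+p_t'V=Gp_t,\qquad \operatorname{Im}G\ge c,\qquad V(t,f)=i\kappa f\ \text{ for }|f|\ge R .$$

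*Proof.* The equation and the inequality $\operatorname{Im}G>d$ are convex conditions on $(V,G)$. They have the following local solutions.

- Where $p_t'\neq0$, take $G=i(d+1)$ and solve for $V$.
- Near the critical points, take $V=0$ and $G=\partial_tp_t/p_t$.
- For large $|f|$, take $V=i\kappa f$. Then $G\to i\kappa d$ uniformly as $f\to\infty$.

Patch these with a partition of unity, using only the last solution near infinity. By compactness and the limit at infinity, $\inf\operatorname{Im}G>d$. ∎

### 3.2 The local model

For a complex function $a(z,w)$, let $J_a$ be the almost complex structure whose $(1,0)$-forms are spanned by $dz$ and $dw-a\,d\bar z$. Explicitly,

$$J_a(\xi_1,\xi_2)=(i\xi_1,\ i\xi_2-2ia\bar\xi_1).$$

It is tamed by the Euclidean symplectic form where $|a|<1$. A map $\zeta\mapsto(z,w)$ is $J_a$-holomorphic exactly when

$$z_{\bar\zeta}=0,\qquad w_{\bar\zeta}=a(z,w)\,\overline{z_\zeta}.\tag{2}$$

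Let $\beta=\Delta^2\gamma\in B_n$ with $\gamma$ a positive word. The generators missing from $\gamma$ cut the strands into consecutive blocks, indexed by $k=1,2,\dots$. Let $d_k$ be their sizes, so that $\sum d_k=n$.

Apply Lemmas 1 and 2 to each block. This gives $p_{k,t}$, $V_k$, $G_k$ and $c_k>d_k$. Let $b_{kj}(t)$ be the roots of $p_{k,t}$, and choose a common $R$ larger than all $|b_{kj}(t)|$. For small $\varepsilon>0$, the geometric braid

$$b^\varepsilon(t)=\{ke^{it}+\varepsilon b_{kj}(t)\}_{k,j}$$

is admissible. It represents $\beta$, because $e^{-it}b^\varepsilon(t)$ consists of the blocks of $\gamma$ placed side by side.

Write $t=\arg z$. Define lines $\ell_k$, *horns* $H_k$, and rescaled coordinates $f_k$ by

$$\ell_k=\{w=kz\},\qquad H_k=\{|w-kz|\le R|z|^\kappa\},\qquad f_k=\frac{w-kz}{|z|^\kappa}.$$

Set $a=0$ on $\{z=0\}$, and elsewhere put

$$a=\sum_k\frac{|z|^\kappa}{2\bar z}\bigl(\kappa f_k+iV_k(t,f_k)\bigr).\tag{3}$$

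The $k$th term vanishes outside $H_k$, and $a=O(|z|^{\kappa-1})$. So $a$ is continuous, and it is smooth away from the origin.

Work in a ball $\Omega$ about $0$ so small that $|a|<1$ and distinct horns meet only at $0$. Write $z=e^{s+it}$. By (2) and (3), a graph $w=kz+e^{\kappa s}f(s,t)$ that avoids the other horns is $J_a$-holomorphic exactly when

$$f_s+if_t=iV_k(t,f).\tag{4}$$

Lemma 2 gives $\dot b_{kj}=V_k(t,b_{kj})$, so $f=b_{kj}(t)$ solves (4). Hence

$$C_0=\{w=kz+|z|^\kappa b_{kj}(t)\text{ for some }k,j;\ z\ne0\}\cap\Omega$$

is a $J_a$-holomorphic surface. The continuous function

$$P(z,w)=\prod_{k,j}\bigl(w-kz-|z|^\kappa b_{kj}(t)\bigr)$$

vanishes in $\Omega$ exactly on $C_0\cup\{0\}$. It is holomorphic in $w$, with simple zeros on $C_0$. Its winding number along a loop is therefore the intersection number of $C_0$ with any spanning disc in $\Omega\setminus\{0\}$.

### 3.3 The multiplicity estimate

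**Proposition 3.** *Let $u:(\mathbb C,0)\to(\Omega,0)$ be a nonconstant $J_a$-holomorphic germ that maps no nonempty open set into $C_0$. Let $\mu(\rho)$ be the winding number of $P\circ u$ on $|\zeta|=\rho$. It is defined for all but countably many small $\rho$, and one of the following holds.*

1. *Near $0$, the map $u$ is a holomorphic embedding in the ordinary sense, is transverse to every $\ell_k$, and meets the horns only at $0$. Moreover $\mu(\rho)=n$ for small $\rho$.*
2. *We have $\mu(\rho)>n$ for all small $\rho$ at which it is defined.*

*Proof.* Write $u=(z,w)$. By (2), $z$ is holomorphic. If $z\equiv0$, then $w$ is holomorphic and $P\circ u=w^n$, and the claim follows.

Otherwise choose the coordinate so that $z=\zeta^m$. Intersections with $C_0$ are isolated in the punctured disc, so $\mu(\rho)$ is defined for all but countably many small $\rho$.

Put $N=m\kappa$ and $l=\lfloor N\rfloor$, so that $m\le l<N<l+1$. By (2), the function $g=w_{\bar\zeta}$ is $O(|\zeta|^{N-1})$. On a small disc $D$ define

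$$v(\zeta)=\frac1\pi\int_D\Bigl(\frac\zeta\xi\Bigr)^{l+1}\frac{g(\xi)}{\zeta-\xi}\,d^2\xi .$$

This differs from the Cauchy transform of $g$ by a polynomial in $\zeta$, so $v_{\bar\zeta}=g$. Since $0<N-l<1$, rescaling the integral gives

$$|v(\zeta)|\le \mathrm{const}\cdot|\zeta|^{l+1}\int_{\mathbb C}\frac{|\xi|^{N-l-2}}{|\zeta-\xi|}\,d^2\xi=O(|\zeta|^N).$$

As $w-v$ is holomorphic, we obtain

$$w=h(\zeta)+O(|\zeta|^N),$$

where $h$ is a polynomial of degree at most $l$ with $h(0)=0$.

*Case 1: $h\ne k\zeta^m$ for every block index $k$.* Let $j_k$ be the vanishing order of $h-k\zeta^m$, so that $1\le j_k<N$. Then $|w-kz|/|z|^\kappa\to\infty$ as $\zeta\to0$. Thus $u$ avoids all horns on a punctured disc, and it is holomorphic in the ordinary sense near $0$.

For small $\rho$ we have $\mu(\rho)=\sum d_kj_k$. If every $j_k$ equals $1$, the first alternative holds. Otherwise the second holds.

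*Case 2: $h=k\zeta^m$ for some block index $k$.* Then $u$ avoids the other horns on a punctured disc, and the factors of $P$ from the other blocks contribute $(n-d_k)m$ to $\mu$.

Put $\zeta=e^{(s+it)/m}$, with $s\le s_0$ and $t\in\mathbb R/2\pi m\mathbb Z$. The function $f=f_k\circ u$ is **bounded** and satisfies (4). So $Q=p_{k,t}(f)$ is bounded, and Lemma 2 gives

$$Q_s+iQ_t=iG_k(t,f)\,Q.\tag{5}$$

By hypothesis $Q\not\equiv0$. By the similarity principle, its zeros are isolated and have finite positive order. Hence the winding number $\nu(s)$ of $Q(s,\cdot)$ is nondecreasing in $s$, and

$$I(s)=\int_0^{2\pi m}\log|Q(s,t)|\,dt$$

is continuous. Outside a discrete set of values of $s$, equation (5) gives

$$I'(s)=2\pi\nu(s)-\int_0^{2\pi m}\operatorname{Im}G_k\,dt\ \le\ 2\pi\bigl(\nu(s)-c_km\bigr).$$

Suppose $\nu(s_1)\le d_km$ for some $s_1$. Then $I'(s)\le-2\pi m(c_k-d_k)<0$ for $s\le s_1$, so $I(s)\to+\infty$ as $s\to-\infty$. This contradicts the boundedness of $Q$.

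Therefore $\nu>d_km$, and $\mu=\nu+(n-d_k)m>nm\ge n$. ∎

## 4. Proof of Theorem D

Let $\beta$ and $\beta'$ be as in Theorem D. Put

$$X_0=\{|z|\le2\}\times S^2,\qquad S_\infty=S^2\times\{\infty\}.$$

Represent $\beta'$ by an admissible geometric braid $b'$. Scale it so that $|b_j'|<1$ and so that $|w_{\bar z}|<\frac12$ on the sheets of $\operatorname{Cone}(b')$.

### 4.1 A surface joining the two braids

**Lemma 4.** *After shrinking $\Omega$, there are a properly embedded surface $C\subset X_0\setminus\{0\}$ and a continuous tame structure $J$ on $X$, smooth away from $0$, with the following properties.*

1. *Each component of $C$ is a half-open annulus running from $\partial X_0$ to $0$.*
2. *In $\Omega$ we have $C=C_0$ and $J=J_a$.*
3. *Outside the ball of radius $\frac12$, the surface $C$ agrees with $\operatorname{Cone}(b')\cap X_0$.*
4. *The surfaces $C$, $S_\infty$, and $\{z\}\times S^2$ for $1\le|z|\le\infty$ are $J$-holomorphic.*

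*Proof.* Fix a small $\varepsilon$. Let $\Lambda_\tau(\theta)$, for $0\le\tau\le1$, parametrize a transverse isotopy in $S^3$ from the closure of $b^\varepsilon$ to that of $b'$. Choose a smooth function $\tau(s)$ equal to $0$ for $s\ll0$ and to $1$ for $s\ge-1$. On the embedded surface $(s,\theta)\mapsto e^s\Lambda_{\tau(s)}(\theta)$ in $\mathbb C^2$,

$$d\alpha(\partial_s,\partial_\theta)=e^{2s}\bigl(2\alpha(\partial_\theta\Lambda)+\tau'(s)\,d\alpha(\partial_\tau\Lambda,\partial_\theta\Lambda)\bigr).$$

This is positive if $\tau$ varies slowly enough. We obtain a symplectic surface equal to $\operatorname{Cone}(b^\varepsilon)$ near $0$ and to $\operatorname{Cone}(b')$ outside the ball of radius $\frac12$.

Within the inner conical part, replace the sheets by

$$w=kz+\varphi(|z|)\,b_{kj}(t).$$

Here $\varphi(r)=r^\kappa$ near $0$, $\varphi(r)=\varepsilon r$ beyond an arbitrarily small radius, $0<\varphi(r)\le\varepsilon r$, and $|\varphi'|\le3\varepsilon$. Such a function is obtained by interpolating slowly in $\log r$. The new sheets are disjoint and satisfy $w_{\bar z}=O(\varepsilon)$, with a constant depending only on the $b_{kj}$. They are therefore symplectic. Intersecting with $X_0$ gives $C$.

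Take $J=J_a$ near $0$. Outside the ball of radius $\frac34$ take $J=J_{a'}$, where $a'$ is smooth, has compact support in $\{|z|,|w|<3\}$, satisfies $|a'|<1$, and equals $w_{\bar z}$ on the sheets of $C$ there.

Extend $J$ over the remaining shell, first along $C$ so that it preserves $TC$, and then everywhere. This is possible because the tame structures on a symplectic vector space form a contractible set, as do those preserving a given symplectic plane. ∎

Let $\lambda:[0,\infty)\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ on $[1,\infty)$. For small $\delta>0$, define $J_\delta$ by replacing $a$ with $\lambda(|z|/\delta)\,a$ in $\Omega$. The structures $J_\delta$ are smooth and tame, and they converge uniformly to $J$. Each agrees with $J$ outside the compact set

$$K_\delta=\{|z|\le\delta\}\cap\bigcup_kH_k ,$$

and these sets shrink to $\{0\}$.

The spheres $\{z\}\times S^2$ with $|z|\ge1$ are $J_\delta$-leaves. So all other $J_\delta$-leaves lie in $\{|z|<1\}$.

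### 4.2 The leaf through the singular point

**Lemma 5.** *Let $u:S^2\to X$ be $J$-holomorphic in class $A$. Suppose that its image $S_0$ contains $0$ and lies in $\{|z|\le1\}$. Then:*

1. *$n'=n$ and $S_0\cap C=\emptyset$;*
2. *near $0$, the set $S_0$ is a smooth complex curve transverse to all the $\ell_k$;*
3. *$S_0$ is the $J_\delta$-leaf through $0$ for all small $\delta$.*

*Proof.* Near a point of $u^{-1}(0)$, the coordinate $z\circ u$ is holomorphic. If it vanishes identically there, then $w\circ u$ is holomorphic too. So each point of $u^{-1}(0)$ is either isolated in that set or interior to it. As $u$ is nonconstant, $u^{-1}(0)$ is finite.

No nonempty open set maps into $C$. Otherwise, by unique continuation, $u$ would restrict to a nonconstant proper holomorphic map $S^2\setminus u^{-1}(0)\to C$. Its image would be open and closed in $C$. This is impossible, since every component of $C$ reaches $|z|=2$. Hence all intersections of $u$ with $C$ are isolated and positive.

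The intersection number with $C$ is defined for spheres in the interior of $X_0$ that miss $0$. A generic homotopy also misses $0$, so this number depends only on the homotopy class in $X_0$. For the class $A$ it equals $n'$, as one sees from $\{1\}\times S^2$.

Choose small discs about the points of $u^{-1}(0)$, and perturb $u$ inside them so that it misses $0$. Each disc contributes its winding number $\mu$, which is at least $n$ by Proposition 3. Therefore

$$n\ \ge\ n'\ =\ \sum_{\text{discs}}\mu\ +\ (\text{intersections outside the discs})\ \ge\ n\cdot\#u^{-1}(0).$$

Equality must hold throughout. So $n'=n$, the set $u^{-1}(0)$ is one point, the first alternative of Proposition 3 holds at that point, and $u$ misses $C$.

In particular $S_0\cap K_\delta=\{0\}$ for small $\delta$. Thus $u$ is $J_\delta$-holomorphic, and by (T3) it is an embedding onto a leaf. ∎

Such a sphere exists, by (T4) applied to the $J_\delta$-leaves through $0$. This proves that **$n'=n$**. By part 3 of the lemma, the image $S_0$ is unique.

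### 4.3 The complement is a bundle

The sphere $S_\infty$ meets each $J_\delta$-leaf once and transversely. Define a smooth bundle map $\pi_\delta:X\to S^2$ by sending each leaf to the $z$-coordinate of this intersection. Let $(z_0,\infty)$ be the point of $S_0\cap S_\infty$, so that $|z_0|<1$.

Let $U_\delta$ be the open set formed by the $J_\delta$-leaves that miss $K_\delta$. These leaves are $J$-holomorphic, and they are $J_{\delta'}$-leaves for every $\delta'<\delta$. Hence the sets $U_\delta$ increase as $\delta$ decreases, they miss $S_0$, and the maps $\pi_\delta|_{U_\delta}$ are compatible.

Their union is $X\setminus S_0$. Indeed, suppose the $J_\delta$-leaf through a point $x$ meets $K_\delta$ for arbitrarily small $\delta$. Then (T4) gives a $J$-holomorphic sphere in $\{|z|\le1\}$ through both $x$ and $0$. By uniqueness its image is $S_0$, so $x\in S_0$.

We obtain a smooth sphere bundle with $J$-holomorphic fibres,

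$$\pi:X_0\setminus S_0\longrightarrow E=\{|z|\le2\}\setminus\{z_0\}.$$

Over $1\le|z|\le2$ it is the ordinary projection.

**Lemma 6.** *The surface $C$ is transverse to every fibre of $\pi$.*

*Proof.* Let $C'$ be a component of $C$. It is closed in $X_0\setminus S_0$, so $\pi:C'\to E$ is a proper map of half-open annuli. Over $1\le|z|\le2$ it is a connected covering, of degree $m$ say. It therefore lifts to a proper map of degree one from $C'$ to the connected $m$-fold cover of $E$.

The local degree of this lift at a point is the intersection multiplicity of $C'$ with the fibre through that point. These local degrees are positive, and over each point of the cover they sum to one. So every multiplicity is one, and every intersection is transverse. ∎

Put

$$W=X_0\setminus(S_0\cup C\cup S_\infty).$$

By Lemma 6 and Ehresmann's theorem, $\pi:W\to E$ is a bundle whose fibre is a plane with $n$ punctures. Over $|z|=2$ the punctures form the braid $2b'$. Since $E$ deformation retracts to that circle,

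$$\pi_1(W)=F_n\rtimes_{\beta'}\mathbb Z.\tag{6}$$

Here $F_n$ is the kernel of $\pi_1(W)\to\pi_1(X_0\setminus S_0)=\mathbb Z$. Its generators $g_i$ are positive meridians of $C$, and $g_1\cdots g_n$ is a meridian of $S_\infty$, up to orientation.

### 4.4 The braid near the singular point

Choose holomorphic coordinates $(x,y)$ centred at $0$ in which $S_0=\{x=0\}$. By Lemma 5, $dx(0)$ is nonzero on every $\ell_k$.

There is a smooth path $(x_\tau,y_\tau)$ of coordinate systems with this last property, from $(x_0,y_0)=(z,w)$ to $(x_1,y_1)=(x,y)$. To see this, first deform $(x,y)$ to its linear part by rescaling. The linear systems with the property form the complement of a complex hypersurface in the space of matrices, and this complement is connected.

As a point of $C$ tends to $0$ in $H_k$, both its direction from the origin and its tangent plane approach $\ell_k$. So there are constants $\rho>0$ and $c\ge1$, independent of $\tau$, such that on $C\cap\{|x_\tau|,|y_\tau|\le\rho\}$:

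- $|y_\tau|\le c|x_\tau|$;
- $x_\tau$ is an orientation-preserving local diffeomorphism.

Take $\rho$ small enough that $S_0=\{x=0\}$ throughout the bidisc for $\tau=1$. For small $\eta<\rho/c$, the surface $C$ meets the solid torus

$$T_\tau=\{|x_\tau|=\eta,\ |y_\tau|\le\rho\}$$

in a closed braid that varies by isotopy with $\tau$. At $\tau=0$ this braid is $\eta\,b^{\varepsilon}$ with $\varepsilon=\eta^{\kappa-1}$, which represents $\beta$. Thus $T=T_1$ satisfies

$$T\setminus C\subset W,\qquad\pi_1(T\setminus C)=F_n\rtimes_\beta\mathbb Z.\tag{7}$$

### 4.5 The conjugacy

The oriented link $C\cap T$ is isotopic within $C$ to $C\cap T_0$, and so is homologous in $C$ to $\partial C$. Now $C\cap T$ represents $n$ times the positive generator of $H_1(T)$, and $\partial C$ represents $n$ times the positive generator of $H_1(X_0\setminus S_0)$. So the inclusion $T\subset X_0\setminus S_0$ carries one generator to the other.

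By (6) and (7), the inclusion $T\setminus C\subset W$ therefore induces an endomorphism $\psi$ of $F_n$ with

$$\psi\circ\beta=\operatorname{Inn}(h)\circ\beta'\circ\psi\quad\text{for some }h\in F_n.\tag{8}$$

We check Artin's two conditions for $\psi$.

*Generators.* Each $g_i$ in (7) is a positive meridian of a component of $C$. So $\psi(g_i)$ is conjugate in $\pi_1(W)$ to a generator. Since $\beta'$ permutes the conjugacy classes of the generators, $\psi(g_i)$ is conjugate in $F_n$ to some $g_{j(i)}$.

*The product.* Let $D_0=\{x=0,\ |y|\le\rho\}\subset S_0$. The normal bundle of $S_0$ is trivial, because $A\cdot A=0$. So the field $\partial/\partial(\operatorname{Re}x)$ near $D_0$ extends to a vector field nowhere tangent to $S_0$.

For small $\eta$, its time-$\eta$ flow moves $S_0$ to a disjoint sphere and carries $D_0$ to a meridian disc of $T$. The complementary disc of the moved sphere misses $C$ and meets $S_\infty$ once, transversely. The boundary of the meridian disc is therefore freely homotopic in $W$ to a meridian of $S_\infty$.

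Since $\beta'$ fixes $g_1\cdots g_n$, it follows that $\psi(g_1\cdots g_n)$ is conjugate in $F_n$ to $(g_1\cdots g_n)^{\pm1}$. Abelianizing shows that the sign is $+$ and that $i\mapsto j(i)$ is a permutation.

Compose $\psi$ with an inner automorphism so that it fixes $g_1\cdots g_n$. This preserves the form of (8). By (T5), $\psi\in B_n$.

Now $\operatorname{Inn}(h)=\psi\beta\psi^{-1}\beta'^{-1}$ is a braid, so $h$ commutes with $g_1\cdots g_n$. That element belongs to a free basis, so $h$ is a power of it. Hence

$$\psi\beta\psi^{-1}=\Delta^{2j}\beta'\quad\text{for some }j\in\mathbb Z .$$

The two transverse closures have the same self-linking number, so $e(\beta)=e(\beta')$. This forces $j=0$, and completes the proof of Theorem D. Theorem A and Corollary B follow. ∎

## 5. Proof of Theorem C

The link $L$ is non-split, so all its diagrams are connected. Vogel's algorithm [Vo] turns a connected diagram on $S^2$ into a closed braid diagram without changing the number of Seifert circles. Each step is a Reidemeister II move whose new bigon is a Seifert circle. In particular, every diagram of $L$ has at least $n$ Seifert circles.

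**Part 1.** Suppose a diagram with $n$ Seifert circles is not a closed braid diagram. The last step of the algorithm then creates a Seifert circle that bounds a face and carries exactly two crossings, of opposite signs. It must be one of the two extreme circles of the resulting closed braid. After conjugation, $L$ is therefore the closure of

$$\beta'=\sigma_1^{-1}Y\sigma_1Z,\qquad Y,Z\in\langle\sigma_2,\dots,\sigma_{n-1}\rangle .$$

We use two properties of the left-invariant Dehornoy order [DDRW]. A word containing $\sigma_1$ but not $\sigma_1^{-1}$ represents a braid greater than $1$. Every conjugate of a generator is also greater than $1$.

By Theorem A, $\beta'\Delta^{-2}$ is conjugate to a positive braid, so $\beta'\Delta^{-2}\ge1$. Its inverse is

$$Z^{-1}\,(\sigma_1^{-1}\Delta^2)\,Y^{-1}\sigma_1 .$$

Since $\sigma_1^{-1}\Delta^2$ is a positive braid, this inverse is greater than $1$, a contradiction. So the diagram is a closed $n$-braid diagram, and Theorem A identifies its conjugacy class.

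**Part 2.** Suppose a diagram of $L$ has $c$ crossings and $s$ Seifert circles. Seifert's algorithm gives $s-c\le\chi(L)=n-e(\beta)$. Hence

$$c\ge e(\beta)+(s-n)\ge e(\beta).$$

Every positive word conjugate to $\beta$ attains this bound. Conversely, equality forces $s=n$. By Part 1 the diagram is then the closure of a word conjugate to $\beta$. The length of that word equals its exponent sum, so it is positive.

It remains to connect these diagrams. Call a replacement $YZ\mapsto ZY$, with $Y$ and $Z$ positive braids, a *rotation*. We use two results of [EM, §4].

- Iterated cycling raises the power of $\Delta$ in the normal form to its maximum in the conjugacy class. Cycling a positive braid is a rotation. So rotations take any positive conjugate of $\beta$ to a twist positive braid.
- Two conjugate twist positive braids are joined by a chain of twist positive braids, each obtained from the previous one by conjugation by a permutation braid. Every permutation braid left-divides $\Delta^2$, so each of these steps is a rotation.

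Finally, positive words representing the same braid differ by the positive braid relations [Ga]. Cyclic permutation of a word and commutation of distant generators are isotopies of the closed diagram. The relation $\sigma_i\sigma_{i+1}\sigma_i=\sigma_{i+1}\sigma_i\sigma_{i+1}$ is a Reidemeister III move. ∎
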